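\documentclass[reqno,a4paper]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\ti}{\mathrm i}
\newcommand{\Res}{\operatorname*{Res}}
\newcommand{\PP}{\mathbb P}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\ba}{\mathbf a}

\begin{document}

\title[The incipient infinite cluster and Baxter's $Q$-functions]
{Local statistics of the incipient infinite cluster\\ on the square lattice\\ and Baxter's $Q$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the local statistics of Kesten's incipient infinite cluster for bond percolation on the square lattice. Every local event has a probability in $\mathbb Q(\sqrt2,\sqrt3)$, which can be read off from an explicit multiple contour integral. For instance, the mean degree of the origin is $3\sqrt2-2$, and the vertex $(1,1)$ belongs to the cluster with probability $27/32$. The proof expresses the conditioned measure on a finite cylinder through two solutions of Baxter's $TQ$-relation at crossing parameter $\pi/3$.
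\end{abstract}

\maketitle

\section{Introduction}

Critical percolation in the plane has no infinite cluster, but it has clusters of every finite size. To describe them, Kesten \cite{k} conditioned the cluster of the origin to reach distance $n$ and proved that the measure converges as $n\to\infty$. The limit is called the incipient infinite cluster. J\'arai \cite{j} showed that it is also what one sees from a typical vertex of the largest cluster in a big box. Much is known about its geometry on large scales. On the scale of the lattice, even the probability that an edge at the origin is open has, to our knowledge, not been determined.

For the unconditioned measure, some exact values are available from the dense $O(1)$ loop model. Hu, Bl\"ote, Ziff and Deng \cite{hbzd} derived the nearest-neighbour connection probability on three lattices and tested numerically a conjecture of Mitra and Nienhuis \cite{mn} on the next-nearest one. Povolotsky \cite{p} computed cluster densities on cylinders. Romik \cite{r} studied rational probabilities in the half-plane, and the rationality of a family of them was recently proved in \cite{abc}. On strips, Ikhlef and Ponsaing \cite{ip} found an exact passage probability, see also \cite{z}. The loop model is tractable because its transfer matrix is stochastic and has a polynomial stationary vector \cite{dz}. Conditioning on a connection to infinity leads to a different transfer matrix, for which we have no formula for either the leading eigenvalue or its eigenvector.

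We get around this by an idea taken from Hagendorf and Rosengren \cite{hr}, who extended work of Stroganov \cite{st} to the XYZ spin chain. When the crossing parameter is $\pi/3$, they reduce finite-size correlations to values of two solutions of Baxter's $TQ$-relation, tied together by Wronskian identities. The eigenvector is never needed, and the decisive identity is proved by confining both sides to a small space of functions. We show that a reduction of this kind holds for \emph{all} local observables of conditioned percolation. The point is that only one half of the cylinder has to be stationary. The conditioned half enters solely through its two $Q$-functions. Unlike \cite{hr}, we need no assumption on a $Q$-operator, since we construct these functions as overlaps.

The results are stated in \S 2. Theorem \ref{mt} says that all local probabilities are algebraic, and Theorem \ref{it} gives the formula behind it. In \S 3 we prove the finite-size version, Theorem \ref{ft}. In \S 4 we take the infinite-lattice limit. The $Q$-functions are not explicit, but their ratio is determined by measurable quantities. The star-triangle relation then forces its limit to be an exponential function, and positivity of probabilities selects the exponent. The appendices contain the algebraic verifications.

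Several tools come from earlier work. Our integrand is adapted from \cite{rsz}, and imposing functional equations only at the inhomogeneities is an idea of Aufgebauer and Kl\"umper \cite{ak}. The limiting formula is of the type found for the XXZ chain by Jimbo and Miwa \cite{jm} and, with a twist, by Boos and G\"ohmann \cite{bg}. That such integrals simplify at this anisotropy was observed in \cite{kmst}. The permutation of columns in \S 4 is Baxter's $Z$-invariance \cite{b}, in the probabilistic spirit of \cite{gm}.

We only treat the square lattice and the conditioning on one arm. It would be interesting to do the same for several arms, and in particular to find the local law around a pivotal edge. Site percolation seems to require new ideas.

\section{Statement of results}

\subsection{Local probabilities}

Let $\PP$ be bond percolation on $\mathbb Z^2$ with edge probability $1/2$, and let $D_n=[-n,n]^2$. Kesten's measure \cite{k} is defined on cylinder events by
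$$\nu(E)=\lim_{n\to\infty}\PP(E\mid 0\lra\partial D_n).$$
We call an event \emph{local} if it is determined by the states of finitely many edges and by finitely many relations $x\lra y$.

\begin{theorem}\label{mt}
For every local event $E$, the probability $\nu(E)$ lies in $\mathbb Q(\sqrt2,\sqrt3)$ and is given by a finite sum of explicit residues. If $e$ is an edge at the origin, then
\begin{equation}\label{val}
\nu(e\text{ is open})=\frac{3\sqrt2-2}4,\quad \nu\big(0\lra(1,0)\big)=3-\frac3{\sqrt2},\quad \nu\big(0\lra(1,1)\big)=\frac{27}{32}.
\end{equation}
\end{theorem}

Thus, the mean degree of the origin is $3\sqrt2-2=2.2426\ldots$. By \cite{j}, this is also the limiting mean degree of a uniformly chosen vertex of the largest cluster in $D_n$.

\subsection{Holes and link patterns}

We write $[x]=\sin(x/3)$. Consider a tiling by rhombi, whose vertices are alternately primal and dual. Independently in each rhombus, draw two arcs joining midpoints of adjacent sides. They cut off the two corners of angle $\delta$ with probability $[\pi-\delta]/[\pi+\delta]$, and otherwise the other two corners. The diagonal that they do not cross is an open primal or dual edge. The tiling by squares with sides in the directions $0$ and $\pi/2$ gives $\PP$.

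A \emph{hole} $\Omega$ is a polygon made of tiles, or a \emph{slit}, that is, a path that has been cut open. We label its sides $1,\dots,2k$ counterclockwise and denote their directions by $\theta_1,\dots,\theta_{2k}$. The corner $v_j$ follows side $j$, and $v_0=v_{2k}$.

A \emph{link pattern} is a non-crossing pairing of $2k$ points on the boundary of a disc. It is \emph{punctured} if the disc has a marked point that arcs may not cross. Let $V_k$ and $V_k^\bullet$ be the complex vector spaces with these two kinds of patterns as bases. All corners in one region of a pattern have the same colour, primal or dual. The colour of a punctured pattern is that of the region containing the puncture.

Remove the tiles of $\Omega$ and contract $\partial D_n$ to one vertex. If this vertex is connected to a corner of $\Omega$, the arcs outside $\Omega$ define a primal punctured pattern. Two primal corners are in the same region if and only if they are connected outside $\Omega$, and the puncture marks those connected to $\partial D_n$. We let
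$$\nu_\Omega(\varpi)=\lim_{n\to\infty}\frac{\PP(\text{the pattern is }\varpi)}{\PP(0\lra\partial D_n)}.$$
Since the tiles inside $\Omega$ are independent of those outside, these numbers determine $\nu$ on $\Omega$.

\subsection{The integral formula}

Let $\omega=e^{2\pi\ti/3}$ and $t=-\omega$. We let $\tau$ be a square root of $-1$, with $\tau=\ti$ unless otherwise stated. Let $\mathcal S_k$ be the space of vectors $(u_\ba)$ indexed by the subsets $\ba=\{a_1<\dots<a_k\}$ of $\{1,\dots,2k\}$.

Each arc of a punctured pattern separates an interval of the boundary from the puncture. We call the first and last point of this interval, in cyclic order, the \emph{opener} and the \emph{closer}. The arc \emph{wraps} if the interval contains $v_0$. Define $\iota\colon V_k^\bullet\to\mathcal S_k$ as follows. The component $(\iota\varpi)_\ba$ is zero unless $\ba$ contains one end of each arc of $\varpi$. In that case, it is the product over the arcs of the factors
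$$\begin{array}{l|cc} &\text{opener in }\ba&\text{closer in }\ba\\ \hline
\text{arc does not wrap}&1&t\\
\text{arc wraps}&\tau&t/\tau\end{array}$$
We show in Appendix \ref{sa} that $\iota$ is bijective.

Given $z_1,\dots,z_{2k}$, let
\begin{gather*}
f_a(x)=\frac{\omega^az_a}{\prod_{j\leq a}(x-z_j)\prod_{j\geq a}(x-\omega z_j)},\qquad \Pi(z)=\prod_{i<j}(z_i-\omega z_j),\\
F_\ba(x_1,\dots,x_k)=\prod_{l<m}(x_l-x_m)(x_l-\omega x_m)\prod_{l=1}^kf_{a_l}(x_l),\\
Z_k=\prod_{1\leq l<m\leq k}\omega(z_l^2+z_lz_m+z_m^2).
\end{gather*}
Suppose that $\theta_1,\dots,\theta_k$ differ by less than $\pi$, and that $\theta_{k+1},\dots,\theta_{2k}$ are the numbers $\theta_1+\pi,\dots,\theta_k+\pi$ in some order. With $z_j=e^{2\ti\theta_j/3}$ and $x_l=e^{2\ti y_l/3}$, define $\mu(\theta)\in\mathcal S_k$ by
\begin{equation}\label{mu}
\mu_\ba(\theta)=\frac{(1-\omega)^k\,\Pi(z)}{(1+\ti)^k\omega^{k^2}Z_k}\oint\dotsi\oint F_\ba(x)\prod_{l=1}^k e^{\ti(y_l-\theta_l)/2}\,\frac{dx_l}{2\pi\ti}.
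\end{equation}
Here, $y_l$ runs counterclockwise around the points $\theta_j$, $j\leq a_l$, and $\theta_j-2\pi$, $j\geq a_l$, and around no other poles. These points lie in an interval of length less than $3\pi$, so $\mu$ is continuous, also where angles coincide.

\begin{theorem}\label{it}
Let $\Omega$ be a rectangle of square tiles, so that $\theta$ consists of $m$ entries $0$, then $k-m$ entries $\pi/2$, then $m$ entries $\pi$ and finally $k-m$ entries $3\pi/2$. For each primal pattern $\varpi$, the number $\nu_\Omega(\varpi)$ is the coefficient of $\varpi$ in $\iota^{-1}\mu(\theta)$.
\end{theorem}

\section{Computation on a finite cylinder}

\subsection{The stationary half}

The operator $e_i$ joins the arcs ending at $i$ and $i+1$ and adds a small arc between these points. Closed loops are erased, except that a loop around the puncture gives zero. The rotation $\sigma$ lowers all labels by one, and $c_i$ inserts a small arc between two new points $i$ and $i+1$. Let
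$$R_i(z,z')=\frac{z'-\omega z+\omega^2(z'-z)e_i}{z-\omega z'}.$$
If $z'/z=e^{2\ti\delta/3}$, this equals $([\pi-\delta]+[\delta]e_i)/[\pi+\delta]$. It places a random tile in the corner between sides $i$ and $i+1$, and is invertible for $|\delta|<\pi$.

A \emph{chain} is a list $w=(w_1,\dots,w_{2p})$ with $w_j=e^{2\ti\beta_j/3}$, where $p\geq1$ and the real angles $\beta_j$ differ by less than $\pi$. If $\beta_j-\pi<\theta\leq\beta_j$ for all $j$, a \emph{row} of direction $\theta$ is a ring of $2p$ tiles, the $j$th having sides of directions $\theta$ and $\beta_j$. By the star-triangle relation, rows commute. A tile $R_i$ can also be pulled through a row, which exchanges $w_i$ and $w_{i+1}$.

We need the following results of Di Francesco and Zinn-Justin.

\begin{theorem}[\cite{dz}]\label{dzt}
There are $V_n$-valued polynomials $\Psi(z_1,\dots,z_{2n})$, of degree at most $n-1$ in each variable and equal to $1$ for $n=0$, such that
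\begin{subequations}
\begin{align}
\label{pa}\Psi(\dots,z_{i+1},z_i,\dots)&=R_i(z_i,z_{i+1})\Psi(z),\\
\label{pb}\Psi(z_2,\dots,z_{2n},z_1)&=\sigma\Psi(z),\\
\label{pc}\Psi(\omega y,y,z_3,\dots,z_{2n})&=\prod_{j\geq3}(z_j-\omega^2y)\,c_1\Psi(z_3,\dots,z_{2n}).
\end{align}
\end{subequations}
The sum $Z(z)$ of their coefficients is the Schur polynomial of the partition $(n-1,n-1,\dots,1,1)$. If $w$ is a chain with $Z(w)\neq0$, then $\psi(w)=\Psi(w)/Z(w)$ is a probability vector, which does not change when a row is attached.
\end{theorem}

From now on, chains are \emph{generic}, meaning that their entries are distinct and $Z(w)\neq0$. We write $\phi(z)=\prod_j(z-w_j)$.

\subsection{The conditioned half}

For $u\in V_{k+p}$ and $u'\in V_p^\bullet$, define $u\circ u'\in V_k^\bullet$ by gluing the point $2k+j$ of $u$ to the point $j$ of $u'$, for $1\leq j\leq2p$. When $k=0$ the result is a scalar, and a loop gives zero if it separates the puncture from the corner between the points $2p$ and $1$.

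Attaching a row to the punctured disc gives a non-negative matrix on $V_p^\bullet$. It is irreducible when $\theta<\min\beta_j$, see Appendix \ref{sa}. The rows thus have a common Perron--Frobenius vector $\chi(w)$, with simple eigenvalue $\Lambda(\theta)>0$. It describes a half-infinite cylinder on which no loop may encircle the point at infinity. We normalize it by $\psi(w)\circ\chi(w)=1$ and define
$$G_k(z_1,\dots,z_{2k})=\frac{\Psi(z_1,\dots,z_{2k},w)\circ\chi(w)}{Z(w)}.$$
This is a polynomial of degree at most $p+k-1$ in each $z_j$, and $G_0=1$.

\begin{lemma}\label{gl}
The polynomial $G_k$ does not depend on the order of the entries of $w$. It satisfies the exchange relation \eqref{pa} and
\begin{equation}\label{gr}
G_k(\omega y,y,z_3,\dots,z_{2k})=\phi(\omega^2y)\prod_{j\geq3}(z_j-\omega^2y)\,c_1G_{k-1}(z_3,\dots,z_{2k}).
\end{equation}
For each entry $x$ of $w$ there is a number $\kappa(x)\neq0$, independent of $k$, such that
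\begin{equation}\label{gc}
\prod_{j\geq2}(z_j-\omega x)\,G_k(z',\omega x)=\kappa(x)\prod_{j\geq2}(z_j-\omega^2x)\,\sigma G_k(\omega^2x,z'),
\end{equation}
where $z'=(z_2,\dots,z_{2k})$.
\end{lemma}

\begin{proof}
The exchange relation and \eqref{gr} are inherited from $\Psi$. Let $\tilde w$ be $w$ with $w_i$ and $w_{i+1}$ exchanged. By \eqref{pa}, $\Psi(z,\tilde w)$ is $\Psi(z,w)$ with one more tile. Attach this tile to $\chi(\tilde w)$ instead. Since rows pass through it and $\Lambda$ is simple, we get a multiple of $\chi(w)$. The case $k=0$ shows that the multiple is $1$. This proves the symmetry.

Let $w'$ be $w$ with $x$ removed. We compute the left-hand side of \eqref{gc} with the chain $(x,w')$ and the right-hand side with $(w',x)$. By \eqref{pb} and \eqref{pc}, the vector $\Psi(z',\omega x,x,w')$ is $\Psi(z',w')$ with a small arc joining the entries $\omega x$ and $x$, multiplied by $\prod_y(y-\omega^2x)$. Here, $y$ runs through $z'$ and $w'$. Likewise, $\Psi(\omega^2x,z',w',x)$ is $\Psi(z',w')$ with a small arc joining its last and first points, multiplied by $\prod_y(y-\omega x)$. Moreover, $\chi(w',x)$ is proportional to $\sigma\chi(x,w')$. Both sides are therefore obtained by gluing $\Psi(z',w')$ to $\chi(x,w')$ along $w'$, with the point $x$ left free. This point has label $2k$ on the left and $1$ on the right. The factors coming from $w'$ are non-zero and are absorbed into $\kappa(x)$.
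\end{proof}

Now stack $\chi(w)$, rows of directions $\theta_1,\dots,\theta_k$ and $\psi(w)$, in this order. Cut each row between its last and first tile. This opens a slit with vertices $v_0,\dots,v_k$, where $v_0$ lies on the boundary of $\chi(w)$. Let $g(\theta)\in V_k^\bullet$ be the resulting weighted sum of patterns. For $u\in V_k^\bullet$, let $W_l(u)$ be the total coefficient of the patterns in which $v_l$ is joined to the puncture when the slit is closed again.

\begin{lemma}\label{sl}
With $z_l=e^{2\ti\theta_l/3}$, we have $W_l(g(\theta))=\Lambda(\theta_1)\dotsm\Lambda(\theta_l)$ and
$$g(\theta)=\frac{G_k(z_1,\dots,z_k,\omega z_k,\dots,\omega z_1)}{Z_k\prod_{l=1}^k\phi(\omega^2z_l)}.$$
\end{lemma}

\begin{proof}
For the first claim, absorb the first $l$ rows into $\chi(w)$ and the others into $\psi(w)$. For the second, start from $\Psi(z',\omega y,y,w)$, which is a multiple of $\Psi(z',w)$ with a small arc inserted. Move $y$ through $w$ by \eqref{pa} and rotate by \eqref{pb}. This shows that $\Psi(y,z',\omega y,w)$ is the same multiple of $\Psi(z',w)$ with a cut row attached. Doing this $k$ times, the factors from \eqref{pc} multiply to the stated denominator.
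\end{proof}

\subsection{The $Q$-functions}

Let $A(z,z')$ and $B(z,z')$ be the coefficients in $G_1(z,z')$ of the arc that does not wrap and the arc that wraps, respectively. Define polynomials of degree at most $p$ by
$$P(z)=\frac{A(z,0)+\tau\omega^2B(z,0)}{2\phi(0)},\qquad Q(z)=A(z,0)-\tau\omega^2B(z,0).$$

\begin{lemma}\label{ql}
For each entry $x$ of $w$,
\begin{equation}\label{qd}
Q(\omega x)=\tau\omega^2\kappa(x)Q(\omega^2x),\qquad P(\omega x)=-\tau\omega^2\kappa(x)P(\omega^2x).
\end{equation}
Moreover,
\begin{equation}\label{wr}
P(\omega y)Q(y)+Q(\omega y)P(y)=\phi(\omega^2y).
\end{equation}
\end{lemma}

\begin{proof}
On the coefficients $(A,B)$, the rotation $\sigma$ acts as the swap and $R_1(z,0)$ as $\operatorname{diag}(1,-\omega)$. The case $k=1$, $z_2=0$ of \eqref{gc} thus reads
$$A(\omega x,0)=\omega\kappa(x)B(\omega^2x,0),\qquad -\omega B(\omega x,0)=\omega\kappa(x)A(\omega^2x,0),$$
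which gives \eqref{qd}. Hence, the left-hand side of \eqref{wr} vanishes at the $2p$ zeroes $y=\omega x$ of the right-hand side, and its degree is at most $2p$. The two sides agree at $y=0$, since $A(0,0)=\phi(0)$ and $B(0,0)=0$ by \eqref{gr}.
\end{proof}

The next lemma plays the role of the dimension count in \cite{hr}.

\begin{lemma}\label{ul}
Let $M$ be a constant matrix and $d$ a vector-valued polynomial of degree less than $p$. If $d(\omega x)=\kappa(x)Md(\omega^2x)$ for all entries $x$ of $w$, then $d=0$.
\end{lemma}

\begin{proof}
Making $M$ triangular, we may assume that $d$ is scalar. By \eqref{qd}, there is a constant $c$ such that $d(y)Q(\omega y)-c\,d(\omega y)Q(y)$ vanishes at the $2p$ points $y=\omega x$. Its degree is less than $2p$, so it is zero. If $c=0$ we are done. Otherwise, the poles of $d/Q$ form a set invariant under multiplication by $\omega$. We have $Q(0)\neq0$. If $Q$ vanished at $y$, $\omega y$ and $\omega^2y$, then so would $\phi$, by \eqref{wr}. This is impossible for a chain. Thus, $d/Q$ is a polynomial. But $Q$ has degree $p$ by \eqref{wr}, so $d=0$.
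\end{proof}

\subsection{All patterns in terms of $P$ and $Q$}

Let $r_1,\dots,r_{2k}$ be further variables and put
$$\mathcal L_x=\sum_{j=1}^{2k}r_j\Big(\Res_{x=z_j}-\Res_{x=\omega z_j}\Big).$$
For generic $z$, we define $H(z;r)\in\mathcal S_k$ by
$$H_\ba(z;r)=(1-\omega)^k\omega^{-k^2}\,\Pi(z)\,\mathcal L_{x_1}\dotsm\mathcal L_{x_k}F_\ba(x).$$
It is homogeneous of degree $k$ in $r$. Its coefficients are rational in $z$, and regular where $z_i\neq z_j$ for $i<j$ and $z_i\neq\omega z_j$ for $i\leq j$. We transport $e_i$, $\sigma$ and $c_i$ to $\mathcal S_k$ by $\iota$, and write
$$\widehat H_k(z)=\prod_{j=1}^{2k}Q(z_j)\cdot H(z;r)\Big|_{r_j=P(z_j)/Q(z_j)}.$$
The following lemma is proved in Appendix \ref{ra}.

\begin{lemma}\label{hl}
The function $H$ has the following properties.
\begin{enumerate}
\item[(a)] It has degree at most one in each $r_j$.
\item[(b)] Exchanging $(z_i,r_i)$ and $(z_{i+1},r_{i+1})$ multiplies it by $R_i(z_i,z_{i+1})$.
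\item[(c)] With $z'=(z_2,\dots,z_{2k})$ and $r'=(r_2,\dots,r_{2k})$,
$$\prod_{j\geq2}(z_j-\omega^2z_1)\,H(z',\omega^2z_1;r',-r_1)=-\omega\tau\prod_{j\geq2}(z_j-z_1)\,\sigma H(z;r).$$
\item[(d)] For generic $z'$, $\widehat H_k$ is a polynomial in $z_1$ of degree at most $p+k-1$.
\item[(e)] At $z_1=\omega y$, $z_2=y$,
$$H(z;r)=(r_1+r_2)\prod_{j\geq3}(z_j-\omega^2y)\,c_1H(z_3,\dots,z_{2k};r_3,\dots,r_{2k}).$$
\end{enumerate}
\end{lemma}

\begin{theorem}\label{ft}
For $\tau=\pm\ti$ and all $k\geq0$, we have $\iota G_k=\widehat H_k$.
\end{theorem}

\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. Let $Y=\iota G_k-\widehat H_k$. By (b), $Y$ satisfies the exchange relation. By (a), (c) and \eqref{qd}, it satisfies \eqref{gc}, since $\tau\omega^2\cdot(-\omega\tau)=1$. By (e), \eqref{wr}, \eqref{gr} and the induction hypothesis, it vanishes at $z_1=\omega z_2$. Permuting $z_2,\dots,z_{2k}$, we find that it vanishes at $z_1=\omega z_j$ for each $j\geq2$. For generic $z'$, (d) then gives
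$$Y=\prod_{j\geq2}(z_1-\omega z_j)\,d(z_1),\qquad \deg d\leq p-k<p.$$

Insert this and
$$Y(z',\omega x)=R_{2k-1}(\omega x,z_{2k})\dotsm R_1(\omega x,z_2)\,Y(\omega x,z')$$
in \eqref{gc}. As $x$ runs through $w$, we obtain a homogeneous linear system for the coefficients of $d$. Its matrix is rational in $z'$ and regular at $z'=0$. At that point, each $R_i$ is the invertible constant operator $-\omega-\omega^2e_i$, and the system takes the form of Lemma \ref{ul}. It therefore has full column rank at $z'=0$, and hence for generic $z'$. This proves that $d=0$.
\end{proof}

For $k=1$, evaluating the residues gives
\begin{subequations}\label{ab}
\begin{align}
A(z,z')&=P(z)Q(z')+Q(z)P(z'),\\
B(z,z')&=-\tau\omega\,\frac{z-\omega z'}{z-z'}\big(P(z)Q(z')-Q(z)P(z')\big).
\end{align}
\end{subequations}
By Lemma \ref{sl}, $B(z,\omega z)=\Lambda(\theta)\phi(\omega^2z)$ when $z=e^{2\ti\theta/3}$. That is,
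\begin{equation}\label{wl}
\tau\big(P(z)Q(\omega z)-Q(z)P(\omega z)\big)=\Lambda(\theta)\phi(\omega^2z).
\end{equation}
The identities \eqref{wr} and \eqref{wl} correspond to the two Wronskian relations used in \cite{hr}. Eliminating $P$ gives Baxter's $TQ$-relation
$$\Lambda(\theta)\,(\phi Q)(\omega^2z)=\tau\big((\phi Q)(\omega z)-(\phi Q)(z)\big).$$

For $k=2$, let $N_l(u)$, $l=0,1,2$, be the coefficient in $u\in V_2^\bullet$ of the pairing $\{1,4\},\{2,3\}$ with the puncture in the region of $v_l$. In Appendix \ref{ra}, we deduce the following determinant of Izergin type \cite{i}.

\begin{corollary}\label{dc}
For $s=\pm\ti\omega$ and $m_{ij}=\big(A(z_i,z_j)+sB(z_i,z_j)\big)/(z_i-\omega z_j)$,
$$\sum_{l=0}^2s^lN_l\big(G_2(z)\big)=\omega\,\Pi(z)\,\frac{m_{13}m_{24}-m_{14}m_{23}}{(z_1-z_2)(z_3-z_4)}.$$
\end{corollary}

\section{The infinite-lattice limit}

\subsection{Boundary conditions are forgotten}

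Let $D$ be a box around a hole $\Omega$, and $\xi$ a punctured pattern on $\partial D$. Filling $D\setminus\Omega$ with random tiles turns $\xi$ into a non-negative vector $u_\xi\in V_k^\bullet$. We write $|u|$ for the sum of the coefficients of $u$. The next lemma is a standard form of Kesten's argument, see \cite{k,gps}.

\begin{lemma}\label{cl}
Let $\xi,\xi'$ be primal, with $u_\xi,u_{\xi'}\neq0$. The total variation distance between $u_\xi/|u_\xi|$ and $u_{\xi'}/|u_{\xi'}|$ is at most the probability that $D$ contains no open circuit around $\Omega$. The same holds for dual patterns and dual circuits.
\end{lemma}

\begin{proof}
The vector $u_\xi/|u_\xi|$ is the law of the pattern, conditioned on the increasing event that $\Omega$ is connected to the puncture of $\xi$. By the Harris inequality, this conditioning raises the probability that an edge is open, whatever the states of any other edges. Revealing edges one by one with common uniform variables, we can thus couple both conditioned configurations so that they dominate an unconditioned one. Explore the latter from outside until its outermost open circuit around $\Omega$ is found, and reveal all edges outside this circuit. The circuit is open in both conditioned configurations. Inside it, both have the law of percolation conditioned to connect $\Omega$ to the circuit. We complete them identically, and they then give the same pattern.
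\end{proof}

Let $\theta=(\theta_1,\dots,\theta_k)$ have entries differing by less than $\pi$. Choose $\beta$ in $J_\theta=[\max\theta_l,\min\theta_l+\pi)$ and $\alpha$ in $(\beta-\pi,\beta)$. Consider the tiling of the plane whose columns have direction $\beta$ and whose rows have direction $\alpha$, except for $k$ consecutive rows of directions $\theta_1,\dots,\theta_k$. A slit crosses these $k$ rows between two adjacent columns. A row with $\theta_l=\beta$ is flat and deterministic, so it can be deleted. The corresponding step of the slit is then an edge of direction $\beta$.

This tiling is an isoradial square lattice with angles bounded away from $0$ and $\pi$. Grimmett and Manolescu \cite{gm} proved the box-crossing property for such lattices. In particular, there are almost surely infinitely many disjoint primal circuits, and dual circuits, around the slit.

A vector $u_\xi$ for a larger box is a non-negative combination of those for a smaller box. By Lemma \ref{cl}, $u_\xi/|u_\xi|$ converges as $D$ grows, and the limit depends only on the colour of $\xi$. The same argument shows that $\nu_\Omega$ exists.

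We use the superscript $+$ for the colour of $v_0$ and $-$ for that of $v_1$. Normalize the two limits $\nu^\pm(\theta)$ by $W_0(\nu^+)=W_1(\nu^-)=1$. This is possible, since a connection to the slit can be extended to any given vertex of its colour by opening finitely many edges. Let $\nu(\theta)=\nu^+(\theta)+\nu^-(\theta)$.

We say that a sequence of chains \emph{approaches} $\beta$ if, for each $n$, all but finitely many of them contain $n$ angles within $1/n$ of $\beta$.

\begin{proposition}\label{zp}
If a sequence of chains approaches $\beta$ and their angles lie in a fixed compact subset of $J_\theta$, then
$$g^+(\theta)\to\nu^+(\theta),\qquad g^-(\theta)/\Lambda(\theta_1)\to\nu^-(\theta).$$
The vector $\nu(\theta)$ is independent of $\alpha$ and $\beta$. It is continuous in $\theta$ and invariant under a common shift of all $\theta_l$.
\end{proposition}

\begin{proof}
Choose $\alpha$ so that rows of direction $\alpha$ can be attached to all the chains. By Lemma \ref{gl}, we may reorder each chain so that the $n$ columns on either side of the slit have angles close to $\beta$. We may also extract $n$ rows of direction $\alpha$ from each of $\psi(w)$ and $\chi(w)$. Conditioning on everything outside the resulting box writes $g^\pm$ as a non-negative combination of vectors $u_\xi$. By Lemma \ref{cl}, after normalization it is close to the vector obtained with all boundary vertices of that colour joined to the puncture. For fixed $n$, this last vector and the probability of a circuit are continuous in the angles. Letting $n\to\infty$ proves the convergence, the normalization being given by Lemma \ref{sl}. The same argument, with $\beta$ in the interior of $J_\theta$, proves continuity in $\theta$.

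The vector $g$ does not involve $\alpha$, and one sequence of chains can approach two different values of $\beta$. Hence, $\nu(\theta)$ depends on neither. Rotating the whole tiling gives the invariance under shifts.
\end{proof}

\subsection{The limit of the $Q$-functions}

Fix a sequence of chains with $p\to\infty$, all of whose angles tend uniformly to $\pi$. Take $\tau=\ti$ and write $r(\theta)=(P/Q)(e^{2\ti\theta/3})$.

\begin{lemma}\label{ll}
For $0<\theta<\pi$, we have $\Lambda(\theta)\to1$ and $r(\theta+\pi)/r(\theta)\to\ti$. In particular, $g\to\nu$ for all slits with directions in $(0,\pi)$.
\end{lemma}

\begin{proof}
Consider the slit $(\theta,\theta)$ and take $\alpha=\theta$. The half-turn about $v_1$ preserves the tiling and the slit, and exchanges $v_0$ and $v_2$. Thus, $W_2(\nu^+)=W_0(\nu^+)=1$, and Lemma \ref{sl} gives $\Lambda(\theta)^2\to1$. With $z=e^{2\ti\theta/3}$, \eqref{wr} and \eqref{wl} give
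$$2P(\omega z)Q(z)=(1+\ti\Lambda)\phi(\omega^2z),\qquad 2P(z)Q(\omega z)=(1-\ti\Lambda)\phi(\omega^2z).$$
Both are non-zero, and their ratio tends to $\ti$.
\end{proof}

\begin{proposition}\label{rp}
For $\theta_1,\theta_2\in(0,\pi)$, we have $r(\theta_2)/r(\theta_1)\to e^{\ti(\theta_2-\theta_1)/2}$. If $\theta=\theta_2-\theta_1>0$, then
\begin{equation}\label{nz}
N_0\big(\nu(\theta_1,\theta_2)\big)=N_2\big(\nu(\theta_1,\theta_2)\big)=1-\frac{3\sin^2(\theta/4)}{2\sin^2(\theta/3)}.
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $\theta>0$. Let $X=r(\theta_2)/r(\theta_1)$, and put
$$C=\frac{X+X^{-1}}2,\qquad S=\frac{X-X^{-1}}{2\ti},\qquad \varrho=\frac{[\pi+\theta]}{[\pi-\theta]}.$$
Combine Lemma \ref{sl}, Corollary \ref{dc}, \eqref{wr} and \eqref{ab}, with $z_3=\omega z_2$ and $z_4=\omega z_1$. The sum $\sum_ls^lN_l(g)$ becomes a linear combination of $1$, $X$ and $X^{-1}$. Its coefficients depend on the chain only through the ratios $r(\theta_l+\pi)/r(\theta_l)$, and they converge by Lemma \ref{ll}. When these ratios equal $\ti$, the combination is
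$$\frac{[\pi+\theta][\pi-\theta]}{[\theta]^2}\left\{\frac32\left(\frac{c_+}{[\pi-\theta]}+\frac{s\,c_-}{[\pi+\theta]}\right)\left(\frac{c_-}{[\pi+\theta]}+\frac{s\,c_+}{[\pi-\theta]}\right)-(1+s)^2\right\},$$
where $c_\pm^2=(1\mp S)/2$ and $c_+c_-=C/2$. Since $[\pi+\theta][\pi-\theta]=3/4-[\theta]^2$, this equals $(1+s^2)n_0+sn_1$, with
$$n_0=1-\frac{3(1-C)}{4[\theta]^2},\qquad n_1=\frac{3\varrho(1-S)+3\varrho^{-1}(1+S)-8[\pi+\theta][\pi-\theta]}{4[\theta]^2}.$$

The choices $s=\pm\ti\omega$ give two linear equations for $C$ and $S$. The limiting matrix is invertible, because $1+s^2\neq0$ and $\varrho\neq\varrho^{-1}$. As $g\to\nu$, it follows that $X$ and $X^{-1}$ converge. By Proposition \ref{zp}, the limit is a continuous function $X(\theta)$ of the difference $\theta\in(0,\pi)$ alone. Using three angles, we see that $X(\theta+\theta')=X(\theta)X(\theta')$. Hence, $X(\theta)=e^{\ti\gamma\theta}$ for some $\gamma\in\mathbb C$, and in the limit $C=\cos\gamma\theta$, $S=\sin\gamma\theta$.

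There are three patterns with the colour of $v_0$. If $b$ is the weight in $\nu$ of the one whose puncture touches both $v_0$ and $v_2$, then
\begin{equation}\label{nb}
N_0+b=W_0=1,\qquad N_2+b=W_2=1,
\end{equation}
where we used Lemma \ref{ll}. Thus, $N_0=N_2=n_0$ and $N_1=n_1$.

It remains to find $\gamma$. We have $0\leq N_1\leq W_1=1$, whereas $\varrho\to\infty$ as $\theta\to\pi$. This forces $\sin\gamma\pi=1$, that is, $\gamma\in1/2+2\mathbb Z$. Next, $N_0\geq0$ gives $\cos\gamma\theta\geq1-4[\theta]^2/3>0$ on $(0,\pi)$, so $|\gamma|\leq1/2$. We conclude that $\gamma=1/2$.
\end{proof}

\subsection{Proof of Theorem \ref{it}}

Let $\theta_1,\dots,\theta_k\in(0,\pi)$ be distinct, and put $\theta_{2k+1-l}=\theta_l+\pi$. By Lemma \ref{sl}, Theorem \ref{ft} and \eqref{wr},
$$\iota g(\theta)=\frac{H(z;r)}{Z_k\prod_{l=1}^k\big(r(\theta_l)+r(\theta_l+\pi)\big)},\qquad r_j=r(\theta_j).$$
The right-hand side is homogeneous of degree zero in $r$. By Lemma \ref{ll} and Proposition \ref{rp}, its limit is obtained by taking $r_j=e^{\ti\theta_j/2}$. The function $e^{\ti y/2}$ equals $r_j$ at $y=\theta_j$, where $x=z_j$, and $-r_j$ at $y=\theta_j-2\pi$, where $x=\omega z_j$. The limit is therefore \eqref{mu}. Both $\mu$ and $\nu$ are continuous and invariant under shifts, so
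\begin{equation}\label{slit}
\iota\nu(\theta_1,\dots,\theta_k)=\mu(\theta_1,\dots,\theta_k,\theta_k+\pi,\dots,\theta_1+\pi)
\end{equation}
whenever the $\theta_l$ differ by less than $\pi$.

Now take $k-m$ angles $\pi/2$ followed by $m$ angles $0$. By Proposition \ref{zp}, we may compute $\nu(\theta)$ with $\alpha=0$ and $\beta=\pi/2$. This is the tiling by squares, with a slit along two sides of the rectangle $\Omega$. Any two primal vertices are exchanged by a half-turn of this tiling. Since the limits do not depend on the boundary condition, $\PP(v\lra\partial D_n)/\PP(0\lra\partial D_n)\to1$ for every primal $v$. The primal part of $\nu(\theta)$ thus has the same normalization as $\nu_\Omega$.

Filling $\Omega$ with its tiles turns it into the slit. The primal part of $\nu(\theta)$ is therefore obtained from $\nu_\Omega$ by a product of operators $R_i=(1+e_i)/2$. By Lemma \ref{hl} (b), the same product takes $\mu$ for the rectangle to $\mu$ for the slit. These operators are invertible and preserve colours, so \eqref{slit} completes the proof.
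\qed

\subsection{Proof of Theorem \ref{mt}}

Let $\Omega$ be a rectangle containing the origin and all edges and vertices on which $E$ depends. By the Harris inequality, a large fixed box contains an open circuit around $\Omega$ with conditional probability close to one, uniformly in $n$. On that event, connections between vertices of $\Omega$ are decided inside the box. It follows that
$$\nu(E)=\sum_\varpi\nu_\Omega(\varpi)\,p_E(\varpi),$$
where $p_E(\varpi)$ is the probability that the tiles in $\Omega$, together with $\varpi$, realize $E$ and join $0$ to the puncture. This is a dyadic rational number.

In the variables $e^{\ti y_l/6}$, the integrand of \eqref{mu} is rational. Its coefficients and poles lie in $\mathbb Q(e^{\pi\ti/12})$, as do the prefactor and the entries of $\iota^{-1}$. Hence, $\nu(E)$ lies in the real subfield of this field, which is $\mathbb Q(\sqrt2,\sqrt3)$.

For a slit with two steps and $v_0=0$, \eqref{nz} and \eqref{nb} give
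$$\nu(v_0\lra v_2)=b=\frac{3\sin^2(\theta/4)}{2\sin^2(\theta/3)}.$$
The vertex $v_2$ is a nearest neighbour of $0$ for $\theta=\pi/2$, and a diagonal neighbour for $\theta=0$, which is covered by continuity. This proves the last two identities in \eqref{val}. Finally, if $e=\{0,v\}$, then
$$\PP(e\text{ open},\,0\lra\partial D_n)-\PP(e\text{ closed},\,0\lra\partial D_n)=\PP(v\lra\partial D_n,\,0\not\lra\partial D_n).$$
In the limit, this reads $2\nu(e\text{ is open})-1=N_2=3/\sqrt2-2$.
\qed

\appendix

\section{Punctured link patterns}\label{sa}

The map $\iota$ is the usual passage from loops to spins, see \cite{ms}. We record the operators on $\mathcal S_k$ that it intertwines with $e_i$, $\sigma$ and $c_i$.

If $\ba$ contains both or neither of $i$ and $i+1$, then $(e_iu)_\ba=0$. If $u'$ and $u''$ are components whose index sets differ only in that the first contains $i$ and the second $i+1$, then $e_i$ acts by
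$$(u',u'')\mapsto(t^{-1}u'+u'',\,u'+tu'').$$
The rotation is $(\sigma u)_{\ba-1}=\tau^{\pm1}u_\ba$, with the plus sign if $1\in\ba$ and with labels taken modulo $2k$. The operator $c_i$ inserts two points, of which either $i$ belongs to the index set, with factor $1$, or $i+1$ does, with factor $t$. For $\sigma$ and $c_i$, these formulas restate the definition of $\iota$. For $e_1$, one inspects the possible arcs at $1$ and $2$, and the other $e_i$ are its conjugates under $\sigma$. An ordinary loop gets weight $t+t^{-1}=1$ and a loop around the puncture $\tau+\tau^{-1}=0$.

Punctured patterns are determined by their openers, so both spaces have dimension $\binom{2k}k$. To prove that $\iota$ is surjective, let $\ell$ be a linear form vanishing on its image. By induction on $k$, $\ell$ vanishes on $c_i\mathcal S_{k-1}$ for $1\leq i<2k$, and on $\sigma c_1\mathcal S_{k-1}$. The first conditions give $\ell_\ba=c\,\omega^{-a_1-\dots-a_k}$ for a constant $c$. The last one gives $c(\tau^2-\omega^{2k})=0$. Since $\tau^2=-1$, we have $c=0$.

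We also used that a row acts irreducibly on punctured patterns. With positive probability it acts as a rotation by one step, or as that rotation combined with any one $e_i$, where $i$ is taken cyclically. Apply $e_i$ at every corner whose colour is opposite to that of the puncture. This closes no loop around the puncture and produces the pattern of small arcs of the given colour. The two patterns of small arcs are exchanged by rotation. Any other pattern has a small arc directly inside another arc, and is obtained by applying some $e_i$ to a less nested pattern. By induction, it can be reached as well.

\section{Residue identities}\label{ra}

We write $I_\ba=\mathcal L_{x_1}\dotsm\mathcal L_{x_k}F_\ba$. In each term of this sum, $x_l$ sits at a pole $z_j$ with $j\leq a_l$ or at a pole $\omega z_j$ with $j\geq a_l$.

\begin{proof}[Proof of \emph{Lemma \ref{hl}}]
(a) Terms with two variables at the same pole vanish because of the factor $x_l-x_m$. If $x_l=\omega z_j$ and $x_m=z_j$, then $a_l\leq j\leq a_m$. Hence $l<m$, and the factor $x_l-\omega x_m$ vanishes.

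(b) Write $z=z_i$, $z'=z_{i+1}$ and let $s_i$ denote the exchange. Since $\Pi$ is $z-\omega z'$ times a symmetric factor, we must show that
$$(z'-\omega z)(s_iI-I)=\omega^2(z'-z)\,e_iI.$$
The functional $\mathcal L$ is symmetric, and so is $f_a$ for $a\neq i,i+1$. Up to a common symmetric factor, $f_i=z(x-z')$ and $f_{i+1}=\omega z'(x-\omega z)$. Then,
$$s_if_i-f_i=t^{-1}(s_if_{i+1}-f_{i+1})=x(z'-z),\qquad t^{-1}f_i+f_{i+1}=\omega x(z'-\omega z).$$
This settles the components containing at most one of $i$ and $i+1$. If $a_l=i$ and $a_{l+1}=i+1$, the antisymmetric part of $f_i(x_l)f_{i+1}(x_{l+1})$ is proportional to $\omega x_l-x_{l+1}$. Its product with $(x_l-x_{l+1})(x_l-\omega x_{l+1})$ is antisymmetric in $x_l$ and $x_{l+1}$. The other factors are symmetric in these variables, so the contribution is zero.

(c) Use a tilde for quantities formed from $(z',\omega^2z_1;r',-r_1)$. For $a>1$ we have $\tilde f_{a-1}=\omega^{-1}f_a$, and the poles carry the same weights as before. Hence, $\tilde I_{\ba-1}=\omega^{-k}I_\ba$ if $1\notin\ba$.

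If $1\in\ba$, substitute $x=\omega^2y$ in the last variable of $\tilde I_{\ba-1}$. Then
$$\tilde f_{2k}(x)\,dx=\omega^{1-2k}f_1(y)\,dy,\qquad (x_m-x)(x_m-\omega x)=\omega^2(y-x_m)(y-\omega x_m),$$
and the weight of each pole of this variable changes sign. This gives $\tilde I_{\ba-1}=-\omega^{-k}I_\ba$. In both cases, $\tilde I=\tau\omega^{-k}\sigma I$. The claim follows, since
$$\frac{\tilde\Pi}\Pi=-\omega^{1-2k}\prod_{j\geq2}\frac{z_j-z_1}{z_j-\omega^2z_1}.$$

(d) By (a), the zeroes of $Q(z_1)$ cause no poles. Other singularities can only arise when poles of some $f_a$ collide. The pole $\omega z_1$ occurs only in $f_1$, which has no pole $z_j$ with $j\geq2$. There remain three cases.

At $z_1=0$, the factor $z_1$ in $f_1$ keeps the residues finite. Near $z_1=z_j$, the residues at the colliding poles combine into contour integrals with the holomorphic weights $(P/Q)(x)$ and $-(P/Q)(\omega^2x)$, so they are regular. At $z_1=\omega z_j$, each variable sitting at one of the two colliding poles contributes at most a simple pole. There are at most two such variables, and if there are two then $x_l-x_m$ cancels one order. The remaining pole is cancelled by $\Pi$.

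As $z_1\to\infty$, a variable that does not sit at $z_1$ or $\omega z_1$ contributes $O(z_1^{-1})$. At most one variable does sit there. It contributes $O(z_1^{1-2k})$ from its residue and $O(z_1^{2k-2})$ from the factors linking it to the other variables. Thus, the coefficients of $I$ are $O(z_1^{-k})$ and those of $H$ are $O(z_1^{k-1})$. This gives the degree bound.

(e) By the proof of (d), the coefficients of $H$ are regular at $z_1=\omega^{\pm1}z_2$. Clearing the denominator in (b) and putting $z_1=\omega z_2$ gives $e_1H=H$. Hence, $H$ lies in the image of $c_1$, and it suffices to compute the components with $a_1=1$, $a_2\geq3$.

Since $\Pi$ vanishes, only the singular terms $x_1=z_1$ and $x_1=\omega z_2$ survive. Together with the factors of $\Pi$ that involve $z_1$ or $z_2$, they contribute
$$\frac{\omega(r_1+r_2)}{1-\omega}\prod_{j\geq3}(y-\omega z_j)=\frac{\omega^{2k-1}(r_1+r_2)}{1-\omega}\prod_{j\geq3}(z_j-\omega^2y).$$
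At $x_1=\omega y$ we have $(x_1-x)(x_1-\omega x)=\omega(x-z_1)(x-z_2)$. This factor turns $f_a(x)$, $a\geq3$, into the function $f_{a-2}(x)$ formed from $z_3,\dots,z_{2k}$. The constant in the definition of $H$ cancels $\omega^{2k-1}/(1-\omega)$.
\end{proof}

\begin{proof}[Proof of \emph{Corollary \ref{dc}}]
Take $\tau=\pm\ti$ and $s=t/\tau$. The left-hand side is then $(\iota G_2)_{\{1,2\}}$, and $A+sB=(\iota G_1)_{\{1\}}$. Let $d_i(x)=(x-z_i)(x-\omega z_i)$. Direct expansion gives
\begin{multline*}
(x_1-\omega x_2)(x_1-z_2)(x_2-\omega z_1)-(x_2-\omega x_1)(x_2-z_2)(x_1-\omega z_1)\\
=\frac{d_1(x_1)d_2(x_2)-d_2(x_1)d_1(x_2)}{z_1-z_2}.
\end{multline*}
Symmetrizing $F_{\{1,2\}}$ in $x_1$ and $x_2$, and using the Cauchy determinant for the factors $x_l-\omega z_3$ and $x_l-\omega z_4$, we obtain
$$I_{\{1,2\}}=\frac{z_1z_2}{\omega(z_1-z_2)(z_3-z_4)}\det_{\substack{i=1,2\\ j=3,4}}\left(\mathcal L_x\frac1{d_i(x)(x-\omega z_j)}\right).$$
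By definition, $(1-\omega)z_i(z_i-\omega z_j)$ times the entry $(i,j)$ is $H_{\{1\}}(z_i,z_j;r_i,r_j)$. The result now follows from the cases $k=1$ and $k=2$ of Theorem \ref{ft}.
\end{proof}

\end{document}
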